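\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\LL{\mathcal{L}}
\newcommand\GG{\mathcal{G}}
\newcommand\HH{\mathcal{H}}
\newcommand\EE{\mathbf{E}}
\newcommand\PR{\mathbf{P}}
\newcommand\q{\mathfrak{q}}
\newcommand\ba{\mathbf{a}}
\newcommand\one{\mathbf{1}}
\newcommand\ve{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{The frequency of soluble Fermat equations}
\author{Claude}
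\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the coefficients of size at most $H$ for which
$a_1x_1^d+a_2x_2^d+a_3x_3^d=0$ has a non-zero integer solution. For $d=3$
there are at most $(c_0+o(1))H^3/(\log H)^2$ of them, with an explicit
$c_0=2.916\ldots$. Equality follows from the recently announced $3$-converse
to the theorem of Gross--Zagier and Kolyvagin. For $d\ge4$ we save
$(\log H)^{3-\ve}$ over the trivial bound, or $(\log H)^{5/2-\ve}$ if $d=6$.
\end{abstract}

\maketitle

\section{Introduction}

Given an integer $d\ge2$ and $\ba\in\ZZ^3$, consider the plane curve
\[
C_d:\quad a_1x_1^d+a_2x_2^d+a_3x_3^d=0 .
\]
We write $N_d(H)$ for the number of $\ba\in[-H,H]^3$ such that $C_d$ has a
rational point. Our aim is to estimate $N_d(H)$ by means of global
obstructions to solubility. We begin with cubics.

\begin{thm}\label{t:cubic}
As $H\to\infty$ we have
\[
N_3(H)\le(c_0+o(1))\frac{H^3}{(\log H)^2},\qquad
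c_0:=\frac{24\,\zeta(2)\zeta(3)^2}{\zeta(6)\,\Gamma(\frac13)^3}=2.916\ldots .
\]
This holds with equality, given the following statement.
\begin{itemize}
\item[(C)] If the $3^\infty$-Selmer group of $X^3+Y^3+nZ^3=0$ over $\QQ$ has
corank $1$, then this elliptic curve has rank $1$.
\end{itemize}
\end{thm}

Statement (C) is a special case of the converse theorems announced by Kriz
\cite{kriz} and by OpenAI \cite{oa}; see \cite{bt} for an account of the
latter. It also follows from the finiteness of $\Sha$. Since these works are
preprints, we keep (C) separate. Without it, we prove that
$c_0H^3/(\log H)^2$ is the asymptotic number of everywhere locally soluble
$C_3$ whose class is divisible in the Tate--Shafarevich group of the Jacobian.

In higher degree we obtain the following unconditional bounds.

\begin{thm}\label{t:high}
Let $\ve>0$. For $d\ge4$ with $d\neq6$ we have
\[
N_d(H)\ll_{d,\ve}\frac{H^3}{(\log H)^{3-\ve}} .
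\]
Moreover $N_6(H)\ll_\ve H^3/(\log H)^{5/2-\ve}$.
\end{thm}

Extending work of Serre \cite{serre} on conics, Browning and Dietmann
\cite{bd} proved that $N_d(H)\ll H^3/(\log H)^{\psi(d)}$, with
$\psi(d)=3(1-1/d)/\varphi(d)$. The best exponent that we know of in the
literature is $3-3\alpha_d$, where $\alpha_d$ is the mean of $1/\gcd(d,u-1)$
over $u\in(\ZZ/d\ZZ)^*$. It comes from the work of Loughran and Smeets
\cite{ls} and of Koymans, Paterson, Santens and Shute \cite{kpss}. The latter
authors show that $H^3/(\log H)^{3-3\alpha_d}$ is the true order of the number
of everywhere locally soluble curves, so that no local argument can do better.
For $d=3,4,5,6$ their exponents are $1,\frac{15}{8},\frac35,2$, while ours are
$2,3-\ve,3-\ve,\frac52-\ve$. For large prime $d$ their exponent is $3/d$.

We do not expect Theorem \ref{t:high} to be sharp. The truth for $d\ge4$ is
presumably of order $H^2$, and Dietmann and Marmon \cite{dm} have studied the
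case $d\ge6$ under the $abc$-conjecture. We are unable to save a power of $H$.
Our method needs coefficients with many prime factors, and so the triples of
primes make $3$ the limiting exponent for it.

Both theorems rest on an equidistribution result for Frobenius elements at the
ramified primes of nilpotent extensions, proved in \S\ref{s:cube} after some
preparation in \S\ref{s:primes}. The idea of comparing twists at the vertices
of a cube, in order to show that higher Cassels--Tate pairings behave randomly,
is due to Smith \cite{smith}. We implement it with the cube groups of Host and
Kra \cite{hk}; an analogy with Gowers norms is noted by Ellenberg \cite{ell}.
The work closest to Theorem \ref{t:cubic} is that of Koymans and Smith
\cite{ks}, who use a trilinear large sieve to find the distribution of the
$3$-Selmer group of $X^3+Y^3=n$. Here we must follow one prescribed class,
which survives with probability only about $3^{-\omega(n)}$, through all the
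higher descents. This is done in \S\ref{s:ct}. Theorem \ref{t:high} is proved
in \S\ref{s:nil} by descent along coverings of the line, as in Darmon and
Granville \cite{dg}. Like Koymans and Pagano \cite{kp}, we label nilpotent
extensions by their inertia.

\section{Averaging over primes}\label{s:primes}

Let $H$ be large and put
\[
\LL=\log\log H,\qquad y_0=\exp(\LL^5),\qquad y=\exp(\LL^{11}).
\]
A prime is \emph{large} if it exceeds $y$. Each of our arguments involves
finitely many fixed groups and number fields, and $D$ is an integer that is
sufficiently large in terms of them. Implied constants, and constants $c>0$,
may depend on all of these. A quantity is \emph{negligible} if it is
$O(y_0^{-c})$. It remains so after multiplication by $\exp(O(\LL^4))$.

We use a theorem of Lemke Oliver and Smith \cite[\S1.2]{los}. Let $0<\ve<1$.
Then all but $O_{D,\ve}(X^{2\ve})$ of the Galois fields $M\ne\QQ$ of degree at
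most $D$, with $|\disc M|\le X$, satisfy
\begin{equation}\label{eq:los}
\sum_{p\le x}\chi(\mathrm{Frob}_p)\ll x\exp(-c\sqrt{\log x})
\quad\text{for }x\ge(\log|\disc M|)^{2+D/(2\ve)},
\end{equation}
for every faithful irreducible character $\chi$ of $\Gal(M/\QQ)$. Take
$\ve=1/(8D)$, and let $\mathcal E$ be the set of radicals of the discriminants
of the exceptional fields. Since $|\disc M|\ll\mathrm{rad}(\disc M)^D$, the set
$\mathcal E$ has $O(X^{1/4})$ elements up to $X$. Put
\[
\varpi(m)=\sum_{e\in\mathcal E,\ e>y_0}(\gcd(e,m)/e)^{1/2}.
\]

Triples with a zero entry contribute $O(H^2)$ to $N_d(H)$. For the others,
and for $\nu\in\{1,2,3\}$, let $r_\nu$ be the number of large primes dividing
$a_\nu$, and let $m_\nu$ be the largest divisor of $a_\nu$ that is free of
them. Put $m=m_1m_2m_3$ and $r=r_1+r_2+r_3$. We call $\ba$ \emph{regular} if
$a_1a_2a_3/m$ is square-free and
\[
1\le r_\nu\le10\LL,\qquad \omega(m)\le\LL/\sqrt{\log\LL},\qquad
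\varpi(m)\le y_0^{-1/10}.
\]
Only $O(H^3/(\log H)^3)$ triples in $[-H,H]^3$ are irregular. For the
square-free condition and for $r_\nu\ge1$ this is standard. The remaining
conditions follow from Markov's inequality. Indeed the mean of $2^{r_\nu}$ is
$O(\log H)$, that of $\LL^{\omega(m)/2}$ is at most
$\prod_{p\le y}(1+\sqrt\LL/p)^3$, and that of $\varpi(m)$ is at most
$\sum_{e\in\mathcal E,\,e>y_0}8^{\omega(e)}e^{-1/2}\ll y_0^{-1/5}$.

Note that $e^{O(\omega(m))}=(\log H)^{o(1)}$ for regular $\ba$. For fixed
$0<\vartheta\le1$, the usual upper bound for sums of multiplicative functions
gives
\begin{equation}\label{eq:mult}
\sum_{0<|a_\nu|\le2H}\vartheta^{r_\nu}\ll H(\log H)^{\vartheta-1+o(1)}.
\end{equation}

A \emph{cell} is the set of primes in an interval
$(y(1+\LL^{-2})^k,y(1+\LL^{-2})^{k+1}]$, with $k\ge0$ an integer. We partition
the regular triples into \emph{boxes} by fixing the signs, the $m_\nu$, and the
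number of prime factors of each $a_\nu$ in each cell. Within a box each
$a_\nu$ varies by a factor $1+O(1/\LL)$.

Fix a box that meets $[-H,H]^3$; all our estimates will be uniform in it. We
sample it by choosing primes $q_1,\dots,q_r$ independently and uniformly from
the appropriate cells, each index $i$ \emph{belonging} to one of the $a_\nu$.
The $q_i$ are distinct outside an event of negligible probability, and
conditionally on this we obtain the uniform distribution on the box. We write
$\PR$ and $\EE$ for probability and expectation.

\begin{lemma}\label{l:cheb}
Let $R$ be the product of $D!\,m$ and at most $3r$ independent primes, each
uniform in some cell of the box. Outside an event of negligible probability,
$R$ has the following property. Let $M\neq\QQ$ be Galois of degree at most $D$
and unramified outside $R$. Suppose that $M$ is ramified at a large prime, or
that all its quadratic subfields have $|\disc|\le D$. Then for each faithful
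irreducible $\chi$, the mean of $\chi(\mathrm{Frob}_q)$ over any cell is
negligible.
\end{lemma}

\begin{proof}
The cell containing a large prime $p$ has more than $3r\sqrt p$ elements.
Hence $\PR(e\mid R)\ll(\gcd(e,m)/e)^{1/2}$ for square-free $e$. Since
$\varpi(m)$ is negligible, we may assume that no $e\in\mathcal E$ with $e>y_0$
divides $R$. If $M$ is not exceptional then \eqref{eq:los} applies for
$x\ge y$. If it is exceptional then $|\disc M|\ll y_0^D$, and we are in the
second case of the hypothesis. By Stark \cite{stark}, an exceptional zero of
$\zeta_M$ comes from a quadratic subfield, and so is at most $1-c$. The
Chebotarev theorem of Lagarias and Odlyzko \cite{lo} now gives the bound in
\eqref{eq:los} for $\log x\ge10D(\log|\disc M|)^2$, which includes $x\ge y$.
\end{proof}

\section{A cube argument}\label{s:cube}

Let $\GG=\Gal(\overline\QQ/\QQ)$. Fix decomposition groups $\GG_p$ and a
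primitive $d$th root of unity $\zeta_d$. Fix also a finite group $\Pi$, a
nilpotent normal subgroup $G$, an identification $\Pi/G=\Gal(L/\QQ)$, and a
finite set $S$ containing the primes that divide $d|G|\disc L$. A \emph{lift}
is a continuous homomorphism $\rho:\GG\to\Pi$ that induces the restriction map
to $\Gal(L/\QQ)$. Lifts are at most tamely ramified outside $S$.

\begin{lemma}\label{l:gen}
There is a finite set $\Sigma\subset\GG$ such that the image of any tuple of
lifts $\rho:\GG\to\Pi^k$ is generated by $\rho(\Sigma)$ and the images of one
generator of tame inertia, arbitrarily chosen, above each $p\notin S$.
\end{lemma}

\begin{proof}
Let $L'$ be the maximal abelian extension of $L$, of exponent dividing $|G|$,
that is unramified at the finite primes outside $S$. Choose a finite $\Sigma$
mapping onto $\Gal(L'/\QQ)$. Let $B'$ be the group generated by the stated
elements, and let $B=\rho(\GG)\cap G^k$. Since $\rho(\GG)=\rho(\Sigma)B$, the
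group $B'[B,B]$ contains all conjugates of the inertia elements. Modulo these
conjugates and $[B,B]$, the map $\rho$ factors through $\Gal(L'/\QQ)$. Hence
$B'[B,B]=\rho(\GG)$. As $B$ is nilpotent, it follows that $B\subseteq B'$, and
so $B'=\rho(\GG)$.
\end{proof}

The same $\Sigma$ serves for quotients of $\Pi$ by normal subgroups inside $G$.

For each large prime $q$, fix a Frobenius element $F\in\GG_q$ and an element
$\tau$ of the inertia group that generates tame inertia, with
$\tau(q^{1/d})=\zeta_dq^{1/d}$. Choose $g\in\GG$ according to Haar measure, and
replace $F,\tau$ by $gFg^{-1}$ and $g\tau^{1/\mathrm{cyc}(g)}g^{-1}$, where
$\mathrm{cyc}$ is the cyclotomic character. This preserves the normalisation of
$\tau$. Doing this independently for each $q_i$, we obtain a random
\emph{sample} $\q=(\q_1,\dots,\q_r)$, with $\q_i=(q_i,\tau_i,F_i)$. All sets of
samples will be measurable, and are understood to contain only samples with
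distinct $q_i$.

A \emph{lift at $\q$} is a lift that is unramified outside $S$ and
$mq_1\cdots q_r$. Its \emph{type} $T$ consists of its restrictions to $\Sigma$
and to $\GG_p$, for $p\in S$ or $p\mid m$, together with the values
$T_i=\rho(\tau_i)$. There are $e^{O(r+\omega(m))}$ types. By Lemma \ref{l:gen}
there is at most one lift of type $T$ at $\q$, and its image $\Pi_T$ depends
only on $T$.

Let $J$ be a set of indices. Suppose that $\q^0,\q^1$ agree outside $J$ and
involve $r+|J|$ distinct primes. They span a \emph{$J$-cube}, whose vertex
$\epsilon\in\{0,1\}^J$ has $i$th coordinate $\q_i^{\epsilon_i}$ for $i\in J$.
A set $Y$ of samples is \emph{$J$-closed} if it contains the vertex
$\one=(1,\dots,1)$ of a $J$-cube whenever it contains all the other vertices.
Intersections of $J$-closed sets are $J$-closed.

Let $K\subseteq G$ be normal in $\Pi$. Put $K_0=\Pi$ and $K_1=K$, and let
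$K_{s+1}=[K_s,K]$ for $s\ge1$. For a face $\Phi$ of $\{0,1\}^k$, let
$g^\Phi\in\Pi^{\{0,1\}^k}$ be equal to $g$ on $\Phi$ and to $1$ elsewhere. The
Host--Kra group $\HH^k_s$ is generated by the $g^\Phi$ with
$g\in K_{s+\codim\Phi}$. It has the following properties.
\begin{enumerate}
\item[(a)] $\HH^k_s$ is normal in $\HH^k_0$.
\item[(b)] The restrictions of an element of $\HH^{k+1}_s$ to two opposite
facets lie in $\HH^k_s$ and are congruent modulo $\HH^k_{s+1}$.
\item[(c)] If an element of $\HH^k_s$ is trivial away from $\one$, then its
value at $\one$ lies in $K_{k+s}$.
\end{enumerate}
Indeed (a) follows from $[g^\Phi,h^{\Phi'}]=[g,h]^{\Phi\cap\Phi'}$, after which
(b) may be checked on generators, and (c) follows from (b) by induction on $k$.

For the rest of this section we assume that $j\ge1$, that $K_{j+1}=1$, that
$J=\{i_0,\dots,i_j\}$ has $j+1$ elements, and that $T$ is a type with
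$T_i\in K$ for $i\in J$.

\begin{lemma}\label{l:closed}
The set of $\q$ admitting a lift $\rho$ of type $T$ is $J$-closed, and the
tuple of these lifts over a $J$-cube takes values in $\HH^{j+1}_0$. The set
remains $J$-closed if we also prescribe each $\rho(F_i)$ modulo some normal
subgroup of $\Pi$, provided that this subgroup contains $K_j$ when $i\in J$.
\end{lemma}

\begin{proof}
Suppose that lifts of type $T$ exist at all vertices but $\one$, and consider
their tuple. It takes constant values on $\Sigma$, and on inertia at every
prime outside $S$ other than the $2|J|$ varying ones. It sends the inertia
generator of $\q_i^0$ or $\q_i^1$, for $i\in J$, to the restriction of
$T_i^\Phi$, where $\Phi$ is the corresponding facet. By Lemma \ref{l:gen} its
values lie in the projection of $\HH^{j+1}_0$ that forgets the vertex $\one$.
This projection is injective by (c). Thus the tuple extends uniquely to a
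homomorphism into $\HH^{j+1}_0$. By uniqueness, constants extend to constants
and the $T_i^\Phi$ extend to themselves. Hence the new component is a lift of
type $T$ at $\one$.

For $i\notin J$, the same uniqueness in a quotient of $\Pi$ shows that a
prescribed value of $\rho(F_i)$ persists at $\one$. For $i\in J$ we argue
likewise on the facet $\epsilon_i=1$, which has dimension $j$.
\end{proof}

\begin{prop}\label{p:cube}
Let $\psi$ be a character of $K_j$. Suppose that $\psi([g_1,\dots,g_j])\neq1$
for some $\Pi_T$-conjugates $g_l$ of $T_{i_l}$, where the bracket is the
iterated commutator. Let $\sigma\in\Pi$, and let $Y$ be a $J$-closed set such
that each $\q\in Y$ has a lift $\rho$ of type $T$ with
$\rho(F_{i_0})\in\sigma K_j$. Then
\[
f(\q)=1_Y(\q)\,\psi(\sigma^{-1}\rho(F_{i_0}))
\]
has negligible expectation, uniformly in $Y$, $T$ and $J$.
\end{prop}

\begin{proof}
We write $\prod^\pm_\epsilon$ for a product in which a factor is replaced by
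its complex conjugate when $\epsilon$ has an odd number of zeros. By $j+1$
applications of Cauchy's inequality,
\begin{equation}\label{eq:cs}
|\EE f|^{2^{j+1}}\le\EE_{\q^0}\EE_{u,v}
\sideset{}{^\pm}\prod_{\epsilon\in\{0,1\}^J}f(\q^\epsilon),
\end{equation}
where $u=(\q^1_{i_1},\dots,\q^1_{i_j})$ and $v=\q^1_{i_0}$. Here and below,
configurations with a repeated prime make a negligible contribution.

For $a\in K_j$ let $\iota(a)\in\HH^j_0$ be equal to $a$ at $\one$ and trivial
elsewhere. By (c), $\iota$ embeds $K_j$ in $\HH^j_0/\HH^j_1$. Define $\Psi$ on
this quotient by $\Psi(\sigma\iota(a))=\psi(a)$, with $\sigma$ viewed as a
constant tuple, and by $\Psi=0$ off the coset $\sigma\iota(K_j)$. Since
$a^\Phi\in\HH^j_1$ for every edge $\Phi$, we have
\begin{equation}\label{eq:alt}
\Psi((\sigma a_\epsilon)_\epsilon)=
\sideset{}{^\pm}\prod_{\epsilon\in\{0,1\}^j}\psi(a_\epsilon)
\qquad(a_\epsilon\in K_j).
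\end{equation}

Fix $\q^0$. When the facet $\epsilon_{i_0}=0$ has no repeated prime and lies in
$Y$, let $\theta_u:\GG\to\HH^j_0$ be its tuple of lifts. This does not depend
on $v$. Put $\Xi(u,v)=\Psi(\theta_u(F_v))$, where $F_v$ is the Frobenius
element of $v$, and put $\Xi=0$ when $\theta_u$ is undefined.

If all vertices but $\one$ lie in $Y$, then so does $\one$. By (b), the tuple
of lifts on the facet $\epsilon_{i_0}=1$ is then congruent to $\theta_u$ modulo
$\HH^j_1$. By \eqref{eq:alt}, the product over this facet in \eqref{eq:cs}
equals $\Xi(u,v)$. The whole product is therefore $\Xi(u,v)$ times a product of
values of $f$, $\overline f$ and $1_Y$ at vertices other than $\one$. Each of
these factors is independent of one of the $j+1$ variables $u_1,\dots,u_j,v$.
Another $j+1$ applications of Cauchy's inequality remove them. It therefore
suffices to show that
\[
\EE_{\q^0}\EE_{u,u'}|\EE_v\Theta(F_v)|^2,\qquad\text{where}\quad
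\Theta(g)=\sideset{}{^\pm}\prod_{\epsilon\in\{0,1\}^j}
\Psi(\theta_{u^\epsilon}(g)),
\]
is negligible. Here $u^\epsilon_l$ is $u_l$ if $\epsilon_l=1$ and $u'_l$
otherwise, and we may assume that all the $\theta_{u^\epsilon}$ are defined.

Let $\rho$ be the component of $\theta_u$ at $\one$. It has image $\Pi_T$, and
so the inertia generator of $u_l$ has a conjugate $h_l$ with $\rho(h_l)=g_l$.
Put $h=[h_1,\dots,h_j]$. Every other component of any $\theta_{u^\epsilon}$ is
unramified at some $u_l$, and so kills $h$. Hence
\[
\Theta(gh)=\psi([g_1,\dots,g_j])\,\Theta(g)\qquad(g\in\GG).
\]
Now $\Theta$ is a function on the Galois group of a field of bounded degree,
unramified outside $S$, $m$ and the primes of $\q^0,u,u'$. It is orthogonal to
every irreducible character whose kernel contains $h$. The remaining characters
cut out fields that are ramified at the large prime of $u_1$. Since the
distribution of $F_v$ is invariant under conjugation, Lemma \ref{l:cheb}
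completes the proof.
\end{proof}

\section{The Cassels--Tate pairing}\label{s:ct}

In this section $d=3$. If the $v_p(a_\nu)$ are distinct modulo $3$ for some
$p$, then $C_3(\QQ_p)=\emptyset$, and we put $w(\ba)=0$. Otherwise we may
rescale the equation and its variables to obtain positive, pairwise coprime,
cube-free coefficients $b_1,b_2,b_3$. We then put
\[
n=b_1b_2b_3,\qquad w(\ba)=3^{1-\omega(n)} .
\]
The function $w$ is constant on each box. The Jacobian of $C_3$ is
$E:X^3+Y^3+nZ^3=0$, and we write $\Sha=\Sha(E)$. Let $\mathcal A_k$ be the
event that the class of $C_3$ lies in $3^k\Sha$. Let $\mathcal B$ be the event
that every $\mathcal A_k$ holds and $E$ has $3^\infty$-Selmer corank $1$.

\begin{prop}\label{p:cubic}
Fix $k\ge1$. In every box we have $\PR(\mathcal A_k)\ll3^{\omega(m)}w$. If
$\min r_\nu\ge\LL/10$, then $\PR(\mathcal A_k)$ and $\PR(\mathcal B)$ are both
$(1+O(3^{-k})+o(1))w$, with an absolute constant in $O(3^{-k})$.
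\end{prop}

We first deduce Theorem \ref{t:cubic}. For positive $a_\nu$ the function $w/3$
is multiplicative. Its Dirichlet series is $\prod_\nu\zeta(s_\nu)^{1/3}$ times
a series that converges absolutely for $\Re s_\nu>1/2$. With $x=1/p$, the Euler
factor of the latter series at $(1,1,1)$ is
\[
(1-x)\,\frac{(1+x^3+x^6)+(x+2x^2+2x^4+x^5)}{(1-x^3)^3}
=\frac{1-x^6}{(1-x^2)(1-x^3)^2}.
\]
The two brackets come from the cases in which three, or exactly two, of the
valuations are congruent. The coefficients of $\zeta(s)^{1/3}$ have sum
asymptotic to $H(\log H)^{-2/3}/\Gamma(\frac13)$. Allowing for the eight
choices of sign, we obtain
\[
\sum_{0<|a_\nu|\le H}w(\ba)\sim c_0\frac{H^3}{(\log H)^2}.
\]
If $r_1<\LL/10$, then $w\ll3^{\LL/10}9^{-r_1}3^{-r_2-r_3}$. Since
$\frac{\log3}{10}+\frac19<\frac13$, it follows from \eqref{eq:mult} that the
boxes with $\min r_\nu<\LL/10$ contribute $o(H^3/(\log H)^2)$ to
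$\sum3^{\omega(m)}w$. We now sum Proposition \ref{p:cubic} over the boxes that
meet, or that lie in, $[-H,H]^3$. Each of $\mathcal A_k$ and $\mathcal B$
therefore holds for $(c_0+O(3^{-k})+o(1))H^3/(\log H)^2$ triples. A rational
point on $C_3$ implies $\mathcal A_k$. Conversely, $\mathcal B$ and (C) imply
that $\Sha[3^\infty]$ is finite, so that the class of $C_3$ vanishes. Theorem
\ref{t:cubic} follows on letting $k\to\infty$.

We turn to the proof of Proposition \ref{p:cubic}, in a box with $w\ne0$. Let
$\phi:E\to E'$ be the quotient by the subgroup $\{Z=0\}\cong\mu_3$. The dual
isogeny $\hat\phi$ has kernel $\ZZ/3\ZZ$. The image $\bar\eta$ in $H^1(\QQ,E)$
of $\eta\in\QQ^*/\QQ^{*3}=H^1(\QQ,E[\phi])$ is represented by
\begin{equation}\label{eq:torsor}
\eta X^3+\eta^{-1}Y^3+nZ^3=0 .
\end{equation}
Thus $\bar n=0$, and $C_3$ corresponds to $\xi=b_1^2b_2$.

Let $\tilde U\subset\QQ^*/\QQ^{*3}$ be generated by the primes dividing $n$,
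and put $U=\tilde U/\langle n\rangle$, so that $|U|=1/w$. We identify these
spaces for different samples by using exponents as coordinates, and we write
$v_i$ for the exponent of $q_i$. Let $U_0\subset U$ be the subspace on which
all the $v_i$ agree. Then $|U_0|\le3^{\omega(m)}$ and $\xi\notin U_0$.

Put $V_l=\{\eta\in U:\bar\eta\in3^l\Sha\}$, so that $\mathcal A_l$ is the event
$\xi\in V_l$. The Cassels--Tate pairing on $\Sha$ is alternating, and the
annihilator of $\Sha[3^l]$ is $3^l\Sha$ (see \cite{cassels}). For
$\alpha,\eta\in V_l$ we define $\langle\alpha,\eta\rangle_l\in\FF_3$ by pairing
$\beta$ with $\bar\eta$, where $\beta\in\Sha$ and $3^l\beta=\bar\alpha$. This
is a well-defined alternating form on $V_l$, whose kernel contains $V_{l+1}$.

For each prime $\ell\equiv1\bmod3$ fix a non-trivial homomorphism
$\chi_\ell:(\ZZ/\ell\ZZ)^*\to\FF_3$, and define $\chi_3$ likewise on
$(\ZZ/9\ZZ)^*$. Let $P$ consist of the primes $\ell\equiv1\bmod3$ dividing $n$,
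together with $3$ if $n\equiv0,\pm1\bmod9$. The local solubility of
\eqref{eq:torsor} is classical \cite{selmer}, and follows from Hensel's lemma.
If $\eta$ is an $\ell$-adic unit, there is a $\QQ_\ell$-point if and only if
$\ell\notin P$ or $\chi_\ell(\eta)=0$. There is none if $\ell\nmid n$ and
$3\nmid v_\ell(\eta)$. Hence $V_0$ is the $\phi$-Selmer group modulo $n$, and
\[
V_0=\bigcap_{\ell\in P}\ker\lambda_\ell,
\]
where $\lambda_\ell:U\to\FF_3$ evaluates $\chi_\ell$ at a representative prime
to $\ell$.

The \emph{symbols} of a sample are the residues $q_i\bmod9$ and the values
$\chi_\ell(p)$, for distinct primes $\ell,p$ dividing $3mq_1\cdots q_r$ with
$\ell\not\equiv2\bmod3$. They determine the $\lambda_\ell$, and also the maps
$\tilde U\to\QQ_p^*/\QQ_p^{*3}$ for $p\mid3m$. We call the symbols \emph{good}
if the $\lambda_\ell$ are linearly independent, $V_0\cap U_0=0$ and
$\dim V_0\ge r/3$.

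\begin{lemma}\label{l:good}
If the symbols are good, then $V_{l+1}$ is the kernel of
$\langle\ ,\ \rangle_l$ for every $l$, and the $3^\infty$-Selmer corank of $E$
is $\dim\bigcap_lV_l$.
\end{lemma}

\begin{proof}
By local duality, an element of the $\hat\phi$-Selmer group is a character
$\GG\to\FF_3$ whose component at each $\ell$ kills all $\eta\in\QQ_\ell^*$ for
which \eqref{eq:torsor} is soluble. Every component therefore kills $n$, and
those at $\ell\notin P$ kill the units and $\tilde U$. The reciprocity law now
gives a linear relation among the $\lambda_\ell$. This must be trivial, so the
character is everywhere unramified and vanishes.

It follows that $\Sha[3]=\Sha[\phi]$, and $V_0$ maps onto this group. Hence
$V_l$ maps onto $3^l\Sha[3^{l+1}]$. If $\alpha$ is in the kernel of
$\langle\ ,\ \rangle_l$, then $\bar\alpha$ annihilates $\Sha[3^{l+1}]$, whence
$\alpha\in V_{l+1}$. It also follows that $E(\QQ)=\hat\phi E'(\QQ)$, so that
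$E'(\QQ)/\phi E(\QQ)=E'(\QQ)/3E'(\QQ)$ has dimension
$1+\operatorname{rank}E$. Thus $\bigcap_lV_l$ maps onto the $3$-torsion of the
divisible part of $\Sha$, with kernel of dimension $\operatorname{rank}E$.
\end{proof}

\begin{lemma}\label{l:first}
Let $W=3^{|P|}1_{\xi\in V_0}$. Then $\EE W\ll1$. If $\min r_\nu\ge\LL/10$, then
\[
\EE(W1_{\mathrm{not\ good}})\ll e^{-c\LL},\qquad
\EE(W1_{\mathrm{good}}1_{\dim V_0\ \mathrm{odd}})=\tfrac12+o(1).
\]
\end{lemma}

\begin{proof}
We suppress negligible errors. By Lemma \ref{l:cheb} the residues $q_i\bmod9$
are independent and uniform. Condition on the residues modulo $3$, and suppose
that $t$ of them are $1$. Applying Lemma \ref{l:cheb} to cubic characters and
their twists by $(\frac{\cdot}{3})$, we obtain the following fact. If some of
the $q_i$ are fixed, then the $\chi_\ell(q_i)$ are independent and uniform,
where $q_i$ runs over the remaining primes, and $\ell\not\equiv2\bmod3$ runs
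over the fixed primes and the prime divisors of $3m$.

Choose indices $i',i''$ belonging to $a_1,a_2$ respectively, with residue $2$
where possible, and fix all the other primes. For
$\ell\in P\setminus\{q_{i'},q_{i''}\}$, the value $\lambda_\ell(\xi)$ is an
affine function of $\chi_\ell(q_{i'})$ and $\chi_\ell(q_{i''})$ with two
distinct coefficients. Whether $3\in P$ depends only on
$\chi_3(q_{i'})+\chi_3(q_{i''})$. Conditionally on this sum as well, the
expectation of $W$ is therefore at most $9$, and it equals $1$ if
$q_{i'}\equiv q_{i''}\equiv2\bmod3$. In particular $\EE W\ll1$.

Now suppose that $\min r_\nu\ge\LL/10$. Outside an event of probability
$O(e^{-c\LL})$, we have $q_{i'}\equiv q_{i''}\equiv2\bmod3$ and
$|t-r/2|\le r/50$. Then $\dim V_0\ge r-t-2\ge r/3$. A non-trivial relation
$\sum c_\ell\lambda_\ell=0$ implies that $\sum c_\ell\chi_\ell(q_i)=0$ for each
$i\ne i',i''$ with $q_i$ outside the support of $(c_\ell)$. Summing over
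non-zero $(c_\ell)\in\FF_3^{P\cup\{3\}}$, we see that this has probability
$\ll3^{\omega(m)-r}7^t\ll e^{-c\LL}$, since $7^{0.52}<3$. A non-zero element of
$V_0\cap U_0$ is represented by a non-cube $\eta$, composed of primes dividing
$m$, which is a cube modulo each of the $t$ primes. By Lemma \ref{l:cheb} for
$\QQ(\zeta_3,\eta^{1/3})$, such an $\eta$ exists with probability
$\ll3^{\omega(m)-t}$. Neither event involves $q_{i'}$ or $q_{i''}$, which
proves the first estimate.

For good symbols we have $\dim V_0=\dim U-|P|$. Changing the sign of the
residue $q_1\bmod9$ changes $|P|$ by exactly $1$. Hence $\dim U-|P|$ is odd
with probability $1/2$, and the second estimate follows.
\end{proof}

A \emph{history of length $k$} is a non-empty set of samples obtained by
prescribing the symbols and the forms $\langle\ ,\ \rangle_l$ for $l<k$. When
$k\ge1$ we require the symbols to be good. A history determines
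$V_0,\dots,V_k$, and there are $\exp(O(\LL^2))$ histories.

\begin{lemma}\label{l:higher}
Fix $k\ge0$, and let $Y$ be a history of length $k$. If $k\ge1$, assume that
$|V_k|\le\sqrt r$. Suppose that
$\Omega=\sum_s\alpha_s\wedge\eta_s\in\bigwedge^2V_k$ has non-zero image in
$\bigwedge^2(U/U_0)$. Then
$1_Y\prod_s\zeta_3^{\langle\alpha_s,\eta_s\rangle_k}$ has negligible
expectation.
\end{lemma}

\begin{proof}
\emph{Step 1: a formula for the pairings.} Let $l\le k$, and let
$\alpha\in\tilde U$ represent an element of $V_l$. A \emph{certificate} for
$(\alpha,l)$ consists of a cube root of $n$ and a cocycle
$b:\GG\to E'[3^{l+1}]$, unramified outside $3n$, such that $\hat\phi b$ maps
into $\Sha$ and $3^l\hat\phi b$ has class $\alpha$ in $H^1(\QQ,E[\phi])$.

Certificates exist. Indeed, take $\beta\in\Sha$ with $3^l\beta=\bar\alpha$ and
lift it to $H^1(\QQ,E[3^l\phi])$. After adding the Kummer class of a point of
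$E'(\QQ)$, we obtain a Selmer class that maps to $\alpha$. At every place this
class is the image under $\hat\phi$ of a Kummer class for $E'[3^{l+1}]$. Since
$H^2(\QQ,\ZZ/3\ZZ)$ satisfies the Hasse principle, it is the image of a global
class $b$. At each $p\nmid3n$ the class $b$ differs from an unramified one by a
local character, and we remove this ramification by subtracting a cubic
Dirichlet character. The admissible $b$ form a coset of a $3$-group, so the
number $\mathcal N$ of certificates is a power of $3$.

For each $p$, choose $\delta_p\in H^1(\QQ_p,E'[\hat\phi])$ with the same image
as $b$ in $H^1(\QQ_p,E')$, and view it as a character of $\QQ_p^*$. We may take
$\delta_p=0$ for $p\nmid3n$. Up to a sign convention, the definition of the
Cassels--Tate pairing \cite[Definition 3.2]{ms} reads
$\langle\alpha,\eta\rangle_l=\sum_p\delta_p(\eta)$.

\emph{Step 2: certificates as lifts.} The cube root identifies $E,E'$ with the
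corresponding curves $E_1,E_1'$ for $n=1$. The Galois action on torsion points
is thereby twisted by the Kummer cocycle
$\kappa:\GG\to\mu_3\subset\mathrm{Aut}(E_1')$ of the cube root. Put
\[
A=E_1'[3^{l+1}],\quad L=\QQ(E_1'[3^{l+2}]),\quad K=G=A\rtimes\mu_3,\quad
\Pi=G\rtimes\Gal(L/\QQ),
\]
and $S=\{3\}$. A certificate is encoded by the lift
$\rho(g)=(b(g),\kappa(g),g|_L)$ at $\q$. In particular
$\mathcal N\le3^{O(\LL)}$. We have $A\cong\ZZ[\zeta_3]/3^{l+1}$, and
$K_s=(1-\zeta_3)^{s-1}A$ for $s\ge2$. Hence $K_{2l+2}=E'[\hat\phi]$ and
$K_{2l+3}=1$.

Let $\rho$ be any lift at $\q$ whose component $\kappa$ has class $n$. Then
$\tau_i$ acts on $E'[3^\infty]$ as $\zeta_3$. Choose $e\in E_1'[3^{l+2}]$,
depending only on $b(\tau_i)$, with $b(\tau_i)=(\zeta_3-1)e$. On the
decomposition group containing $\tau_i$ and $F_i$, the cocycle $b(g)-(g-1)e$
vanishes on inertia. It therefore takes values in the inertia invariants
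$E'[\hat\phi]$. Thus $\hat\phi b$ is automatically trivial in
$H^1(\QQ_{q_i},E)$, and we may take this unramified character for
$\delta_{q_i}$. For a certificate we obtain
\begin{equation}\label{eq:ct}
\langle\alpha,\eta\rangle_l=\sum_{p\mid3m}\delta_p(\eta)
+\sum_{i\le r}v_i(\eta)\,\delta(T_i,\rho(F_i)),
\end{equation}
where $\delta(T_i,\rho(F_i))=b(F_i)-(F_i-1)e$. Multiplying $\rho(F_i)$ by
$a\in K_{2l+2}$ adds $a$ to this quantity.

Whether a lift is a certificate for $(\alpha,l)$ depends only on its type.
Indeed, the type determines all the valuations of the classes of $\kappa$ and
$3^l\hat\phi b$ in $\QQ^*/\QQ^{*3}$. Moreover, if lifts at two samples agree on
$\GG_p$, then the ratio of the two cube roots lies in $\QQ_p$, and it gives a
$\QQ_p$-isomorphism between the curves that matches the cocycles. For the same
reason, the first sum in \eqref{eq:ct} depends only on the type and the
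symbols.

\emph{Step 3: the choice of $J$.} Put $j=2k+2$. There are distinct indices
$i_2,\dots,i_j$ such that the differences of the corresponding $v_i$ vanish on
$V_k$. This is trivial if $k=0$, and follows from the pigeonhole principle
otherwise. We represent elements of $U$ by elements of $\tilde U$ with
$v_{i_2}=0$. The $v_i$ then span the dual of $U/U_0$. Viewing $\Omega$ as an
alternating form on the dual of $V_k$, we can find $i_0,i_1$ with
$\Omega(v_{i_1},v_{i_0})\neq0$. These indices differ from each other and from
$i_2,\dots,i_j$. Put $J=\{i_0,\dots,i_j\}$.

We split off the plane spanned by $v_{i_1}$ and $v_{i_0}$. Since
$\sum_s\langle\alpha_s,\eta_s\rangle_k$ depends only on $\Omega$, we may
assume that there are $O(\LL)$ terms, that
\[
v_{i_1}(\alpha_1)\ne0,\qquad v_{i_0}(\eta_1)\neq0,\qquad v_{i_1}(\eta_1)=0,
\]
and that $v_i(\eta_s)=0$ for all $i\in J$ and $s\ge2$.

\emph{Step 4: expansion into closed sets.} Say that a function has \emph{cost}
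$X$ if it is a linear combination of indicators of $J$-closed sets, with
coefficients of total modulus at most $X$. Costs multiply under products. A set
with prescribed symbols is $J$-closed, because each symbol involves at most two
coordinates and $|J|\ge3$.

By Lemma \ref{l:closed} and Step 2, the function $\mathcal N$ has cost
$e^{O(\LL)}$. For a suitable constant $C$, the polynomial
\[
Q(X)=X^{-1}\Big(1-\prod_{0\le h\le C\LL}(1-3^{-h}X)\Big)
\]
satisfies $Q(\mathcal N)=1/\mathcal N$ whenever $\mathcal N\neq0$, and
$Q(\mathcal N)$ has cost $e^{O(\LL^2)}$. Let $f$ be a function on $\FF_3$ of
modulus at most $1$. On the samples with the given symbols for which
$\alpha,\eta\in V_l$, we have
\begin{equation}\label{eq:avg}
f(\langle\alpha,\eta\rangle_l)=Q(\mathcal N)\sum_\rho
f(\text{right-hand side of \eqref{eq:ct}}),
\end{equation}
where $\rho$ runs over the certificates. Split this sum according to the type
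and the values $\rho(F_i)$ with $v_i(\eta)\ne0$. By Lemma \ref{l:closed} each
piece is a constant times the indicator of a $J$-closed set, in each of two
cases. The first is $l<k$, for then $K_j=1$. The second is when $l=k$ and
$v_i(\eta)=0$ for all $i\in J$. In both cases the right-hand side of
\eqref{eq:avg} has cost $e^{O(\LL^2)}$.

The history is defined by the symbols, followed by $O(\LL^2)$ successive
conditions of the first kind. The factors with $s\ge2$ are of the second kind.
Using \eqref{eq:avg} once more for $s=1$, we write the function in the lemma
as a linear combination, with coefficients of total modulus $e^{O(\LL^4)}$, of
functions $1_{Y'}\psi(\sigma^{-1}\rho(F_{i_0}))$ as in Proposition
\ref{p:cube}. Here $\rho$ is a certificate for $(\alpha_1,k)$ of some type $T$,
and $\psi$ is a non-trivial character of $K_j\cong\ZZ/3\ZZ$. Each $T_i$ has
$\mu_3$-component $\zeta_3$, so that up to a unit
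\[
[T_{i_1},\dots,T_{i_j}]=(1-\zeta_3)^{2k+1}\big(b(\tau_{i_1})-b(\tau_{i_2})\big).
\]
This is non-zero, since
$3^k\hat\phi b(\tau_i)=\zeta_3^{v_i(\alpha_1)}$ and
$v_{i_1}(\alpha_1)\neq v_{i_2}(\alpha_1)$. The lemma now follows from
Proposition \ref{p:cube}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cubic}]
Negligible errors, even when summed over all histories, are $o(w)$, and we
suppress them. Condition on symbols for which $\xi\in V_0$. Choose a complement
$V'\ni\xi$ to $V_0\cap U_0$ in $V_0$. By Lemma \ref{l:higher} and Fourier
inversion, the restriction of $\langle\ ,\ \rangle_0$ to $V'$ is a uniformly
random alternating form. Hence $\xi\in V_1$ with probability at most
\begin{equation}\label{eq:upper}
3/|V'|\le3^{1+\omega(m)+|P|}w .
\end{equation}
The first assertion now follows from $\EE W\ll1$.

Suppose that $\min r_\nu\ge\LL/10$. By \eqref{eq:upper} and Lemma
\ref{l:first}, the symbols that are not good contribute $o(w)$. For good
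symbols, consider the model in which each $V_{l+1}$ is the kernel of a
uniformly random alternating form on $V_l$. By Lemmas \ref{l:good} and
\ref{l:higher}, $V_1$ has the same distribution as in the model, and so does
$(V_1,\dots,V_k)$ on the event $|V_1|\le\sqrt r$.

In the model, a non-zero $\alpha\in V_l$ lies in $V_{l+1}$ with probability
$3/|V_l|$. Given that $\xi\in V_1$, the space $V_1/\langle\xi\rangle$ is the
kernel of a uniformly random form on $V_0/\langle\xi\rangle$, and so has
expected size at most $4$. Thus the event that $\xi\in V_1$ and
$|V_1|>\sqrt r$ has probability $o(1/|V_0|)$, and we may work in the model.
There we have
\[
\PR(\alpha\in V_k,\ \dim V_k\ge2)\le3^{2-k}/|V_0|
\]
for every $\alpha\ne0$. Summing over $\alpha$ gives
$\PR(\dim V_k\ge2)\le3^{2-k}$. Since $\dim V_k\equiv\dim V_0\bmod2$, it follows
by symmetry that each of the events $V_k=\langle\xi\rangle$ and $\xi\in V_k$
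has probability
\[
\frac{2\cdot1_{\dim V_0\ \mathrm{odd}}+O(3^{-k})}{|V_0|-1}.
\]
Here $|V_0|^{-1}=3^{|P|}w$ and $|V_0|\to\infty$. Averaging over the symbols by
Lemma \ref{l:first}, we obtain $(1+O(3^{-k})+o(1))w$ for both events. Finally,
if the symbols are good and $V_k=\langle\xi\rangle$, then all the later forms
vanish, and Lemma \ref{l:good} shows that $\mathcal B$ holds. Since
$\mathcal B$ implies $\mathcal A_k$, the proof is complete.
\end{proof}

\section{Nilpotent descent}\label{s:nil}

We now prove Theorem \ref{t:high}. Since $N_d(H)\le N_{d'}(H)$ for $d'\mid d$,
we may assume that $d=6$, or that $d\ge4$ is a power of a prime $p$. Let
$\Delta=\Delta_1\supset\Delta_2\supset\cdots$ be the lower central series of
the triangle group $\langle x,y\mid x^d,y^d,(xy)^d\rangle$. We take
$G=\Delta/\Delta_3$ if $d=6$. Otherwise we take
$G=\Delta/\Delta_k^p\Delta_{k+1}$, for some $k\ge2$ divisible by $p-1$. In both
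cases $G$ is finite and nilpotent.

Consider the line $u_1+u_2+u_3=0$ in $\mathbb P^2$, with function field
$\QQ(t)$. It has the local parameter $t_\nu=u_\nu/u_{\nu+1}$ at $u_\nu=0$,
indices being read modulo $3$. By Riemann's existence theorem, $G$ is the group
of a covering of this line over $\overline\QQ$, branched to order $d$ at these
three points. Its function field is Galois over $\QQ(t)$, because $G$ is the
quotient of $\Delta$ by a verbal subgroup. It therefore comes from a finite
Galois extension $\mathcal F/\QQ(t)$, with group $\Pi$ and constant field $L$,
such that $\Gal(\mathcal F/L(t))=G$.

After enlarging $L$ we may assume that $\zeta_d\in L$, and that $\mathcal F$
embeds in each $L((t_\nu^{1/d}))$. We obtain decomposition groups
$\Pi_\nu=\mu_d\rtimes\Gal(L/\QQ)\subset\Pi$. Let $\gamma_\nu\in\Pi_\nu$
correspond to $\zeta_d$. The maximal abelian subcovering is generated by
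$t_1^{1/d}$ and $t_2^{1/d}$. Hence $G^{\mathrm{ab}}=\mu_d^2$ as a Galois module,
and $G$ is generated by any conjugates of $\gamma_1$ and $\gamma_2$.

Let $Z$ be the intersection of $G$ with the centre of $\Pi$, and put
$\vartheta=\max_\nu d/|\langle\gamma_\nu\rangle Z|$. We will show that in every
box
\begin{equation}\label{eq:box}
\PR(C_d(\QQ)\neq\emptyset)\ll e^{O(\omega(m))}\vartheta^r .
\end{equation}

Let us first see why this suffices. By \eqref{eq:mult} it gives
$N_d(H)\ll H^3(\log H)^{3\vartheta-3+o(1)}$. If $d=6$, then $G$ is the product
of $\mu_2^2$ and the Heisenberg group of order $27$. Its centre
$\mu_2^2\times\mu_3^{\otimes2}$ has trivial Galois action, whence
$\vartheta=1/6$, as required.

If $d$ is a power of $p$, let $e_k$ be the dimension of
$\Delta_k/\Delta_k^p\Delta_{k+1}$. This group is a quotient of
$(\mu_p^2)^{\otimes k}$, and so lies in $Z$ when $p-1\mid k$. Thus
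$\vartheta\le dp^{-e_k}$. Since $e_{k+1}\le2e_k$, it is enough to prove that
$e_k$ is unbounded as $k$ runs over all positive integers.

Let $\mathfrak a,\mathfrak b$ be the augmentation ideals of $\FF_p[\Delta]$ and
$\FF_p[\Delta_2]$. As $\Delta/\Delta_2$ is a $p$-group of order $d^2$, we have
$\mathfrak a^{d^2}\subseteq\mathfrak b\,\FF_p[\Delta]$. It follows that
$\Delta_{d^2h}\subseteq1+\mathfrak b^h$ for every $h\ge1$. Now $\Delta_2$ is
the fundamental group of the Fermat curve, which has genus at least $3$, and so
it maps onto a free group of rank $2$. Therefore $\Delta_2/\Delta_{d^2h}$ maps
onto the quotient of this free group by its $h$th dimension subgroup modulo
$p$. By the theorems of Magnus and Witt, the logarithm of the order of that
quotient is $\gg2^h/h$ for $h\ge2$. But $|\Delta_k/\Delta_{k+1}|\le d^{e_k}$,
and so $e_k$ is unbounded. Theorem \ref{t:high} therefore follows from
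\eqref{eq:box}.

It remains to prove \eqref{eq:box}. The fibre of the covering above a rational
point with $u_1u_2u_3\neq0$ gives a lift $\rho$. We claim that, for a suitable
fixed $S$ and any $q\notin S$, this lift is unramified at $q$ unless some
$v_q(t_\nu)>0$. In the latter case we claim that its restriction to any
decomposition group at $q$ is $G$-conjugate to
\begin{equation}\label{eq:local}
g\mapsto\big(g(t_\nu^{1/d})/t_\nu^{1/d},\ g|_L\big)\in\Pi_\nu .
\end{equation}
The first claim holds because the covering of the punctured line extends to a
finite \'etale covering over the $S$-integers. For the second, take a primitive
element of $\mathcal F/\QQ(t)$ that is integral over $\QQ[t_\nu]$. Its
conjugates are power series in $t_\nu^{1/d}$. By Eisenstein's theorem we may
assume that their coefficients are $S$-integers, and that the leading
coefficients of their differences are $S$-units. The series then converge
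$q$-adically to distinct values. These values describe the fibre, and the
Galois action on them is \eqref{eq:local}.

Now let $\mathbf x$ be a primitive integer point on $C_d$, and take
$u_\nu=a_\nu x_\nu^d$. No $u_\nu$ vanishes, since $\ba$ is regular. If
$q\nmid a_1a_2a_3$, then $d$ divides every $v_q(t_\nu)$, and so $\rho$ is a
lift at $\q$. If $i$ belongs to $a_\nu$, then primitivity shows that $q_i$
divides neither of the other two coordinates of $\mathbf u$. Hence
$v_{q_i}(t_\nu)$ is positive and congruent to $1$ modulo $d$. By
\eqref{eq:local}, the pair $(\rho(\tau_i),\rho(F_i))$ lies in the union
$\mathcal P_\nu$ of the $G$-conjugates of $\{\gamma_\nu\}\times\Pi_\nu$. This
last set is normalised by $\langle\gamma_\nu\rangle Z$, so that
\[
|\mathcal P_\nu|\le
\frac{|G|}{|\langle\gamma_\nu\rangle Z|}\,d\,[L:\QQ]\le\vartheta|\Pi| .
\]

Let $s$ be the nilpotency class of $G$, let $I=\{\nu:r_\nu>s\}$, and let $K$ be
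the normal closure in $\Pi$ of the $\gamma_\nu$ with $\nu\in I$. For each
$\nu\in I$, call $s$ of the indices belonging to $a_\nu$ \emph{active} and the
rest \emph{passive}. There are $r'\ge r-3s$ passive indices. Fix the type $T$
of $\rho$, and the values $\sigma_i=\rho(F_i)$ for passive $i$. There are
$\ll e^{O(\omega(m))}(\vartheta|\Pi|)^{r'}$ possible choices, and for each of
them $\Pi_T=\Pi$.

Let $Y_j$ be the set of samples that have a lift to $\Pi/K_j$ with this type
and these values, all taken modulo $K_j$. Since $K_{s+1}=1$, it suffices to
show that
\begin{equation}\label{eq:induct}
\PR(Y_j)\le|\Pi/K_j|^{-r'}\qquad(1\le j\le s+1),
\end{equation}
up to negligible errors.

For $j=1$, fix the coordinates that are not passive. A lift of type $T$ to
$\Pi/K$ is surjective and unramified at the passive primes. By Lemma
\ref{l:gen} it does not depend on the passive coordinates. Since the $T_i$
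generate $G$, each Galois subfield of the field that it cuts out either lies in
$L$ or is ramified at a large prime. By Lemma \ref{l:cheb} the images of the
passive $F_i$ are independent and uniform. This proves \eqref{eq:induct} for
$j=1$.

To pass from $j$ to $j+1$ we work in $\Pi/K_{j+1}$. The samples having a lift
of type $T$, with $\rho(F_i)\in\sigma_iK_j$ for all passive $i$, form a subset
of $Y_j$. We impose the conditions $\rho(F_i)=\sigma_i$ one at a time. Let $Y$
be the set reached at some stage, let $i_0$ be the next passive index, and let
$\psi$ be a non-trivial character of $K_j/K_{j+1}$. This group is generated by
the commutators $[g_1,\dots,g_j]$ of conjugates of the $\gamma_\nu$ with
$\nu\in I$. We can therefore find distinct active indices $i_1,\dots,i_j$ for
which $\psi$ satisfies the hypothesis of Proposition \ref{p:cube}. By Lemma
\ref{l:closed} the set $Y$ is $\{i_0,\dots,i_j\}$-closed. Applying Proposition
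\ref{p:cube} and summing over $\psi$, we find that the condition at $i_0$
divides $\PR(Y)$ by $|K_j/K_{j+1}|$, up to a negligible error. This proves
\eqref{eq:induct}, and with it \eqref{eq:box} and Theorem \ref{t:high}.

\end{document}
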